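# Learning parities from subexponentially many samples requires quadratic quantum memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider learning a hidden vector $x\in\mathbb F_2^n$ from a stream of random linear equations, using an algorithm whose memory is an arbitrary quantum state. We prove that such an algorithm needs $\Omega(n^2)$ qubits or $2^{\Omega(n)}$ samples. This extends Raz's theorem to fully quantum memory. To our knowledge, the best previous bound, due to Liu, Raz and Zhan, was $\Omega(n)$ qubits. Our result follows from a structural statement: up to exponentially small error, $S$ qubits retain no more about $x$ than $O(S/n)$ linear equations do. The main tool is an iterated, operator-valued information contraction bound. It applies to any distribution of equations with large min-entropy, and also gives lower bounds for prediction and testing.

## 1 Introduction

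We study parity learning under a *quantum memory constraint*. A vector $x\in\mathbb F_2^n$ is drawn uniformly, and an algorithm reads samples $(a_t,\langle a_t,x\rangle)$ one at a time, with each $a_t$ uniform. Gaussian elimination finds $x$ with $O(n^2)$ bits of memory and $O(n)$ samples. Exhaustive search finds it with $n$ bits and $O(2^n)$ samples. Raz [17] proved that a classical algorithm needs either quadratic memory or exponentially many samples.

His theorem does not determine what happens when the memory is quantum, since qubits can save an exponential amount of space on other classical streams [11, 12, 21]. Liu, Raz and Zhan [14] showed that an algorithm with hybrid memory needs $\Omega(n^2)$ classical bits, $\Omega(n)$ qubits, or $2^{\Omega(n)}$ samples. This left open whether $o(n^2)$ qubits, or even $O(n)$ qubits, suffice to learn from polynomially many or subexponentially many samples. We show that they do not.

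### 1.1 Our results

**Theorem 1.** *Let $n\ge100$. Consider a one-pass algorithm that keeps at most $n^2/100$ qubits between samples and reads at most $2^{n/50}$ samples. It outputs $x$ with probability at most $3\cdot2^{-n/25}$. It distinguishes its input from a uniformly random stream with advantage at most $3\cdot 2^{-n/50}$.*

The algorithm may apply arbitrary quantum channels, with unlimited computation and temporary workspace. The two algorithms above show that the memory threshold is optimal up to a constant factor, and the sample threshold up to a constant factor in the exponent.

We derive Theorem 1 from a description of the memory (Theorem 4). The joint state of $x$ and an $S$-qubit memory is exponentially close to a mixture of product states. In each of them, $x$ is uniform on an affine subspace of codimension at most $\lceil 2S/n\rceil$. When $S=o(n^2)$ and the number of samples is $2^{o(n)}$, the factor $2$ improves to $1+o(1)$ at the cost of a weaker error bound. Storing samples verbatim attains this leading constant.

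Our main tool resembles the information contraction bound of Acharya, Canonne, Sun and Tyagi [1]. They describe a hard family through orthogonal perturbations, and use Bessel's inequality to limit how many of these a constrained channel can be aligned with. Adaptivity is harmless, because the inequality holds for every history.

Here the parities play the role of the perturbations, and we apply an operator form of Bessel's inequality $m$ times in succession, with adaptively chosen operators in between. The dimension $2^S$ of the memory is paid for once, while each of the $m$ applications gains a factor $2^{-\Omega(n)}$. A resolvent expansion shows that these products control the value of knowing $m$ equations.

### 1.2 Previous and related work

Lower bounds for memory-constrained learning originate in [19, 20], and the quadratic bound for parities was conjectured in [20] and proved in [17]. Later work covers general families of concepts [4, 9, 16, 18], noisy labels [7], testing [8], and multiple passes [10, 15]. All of these results concern classical memory.

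The closest work is [14]. It applies to all extractor matrices, whereas our argument uses linear structure. For parities, Theorem 1 contains its conclusion up to constants, since classical bits may be counted as qubits.

We borrow three ideas.

- Tracking an affine subspace along the stream, and the hitting estimate in Lemma 3, are due to Raz [17].
- Fourier analysis of matrix-valued functions is an established tool against quantum side information [5, 13].
- Lemma 2 adapts the self-avoiding path expansion of perturbation theory and Anderson localization [2, 6]. Our paths avoid the linear span of the earlier steps.

The proofs are self-contained, apart from standard matrix facts and the finite-dimensional minimax theorem.

### 1.3 Notation

Logarithms are binary, and $\chi_a(x)=(-1)^{\langle a,x\rangle}$. A *flat* is a set $C=x_0+W^\perp$, where $W$ is a linear subspace of $\mathbb F_2^n$. We write $W(C)=W$ and $\operatorname{codim}C=\dim W$. The flats strictly containing $C$ are the sets $x_0+V^\perp$ with $V\subsetneq W$.

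We use $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. Trace distance is $d_{\rm tr}(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$. Unless stated otherwise, $\mathbb E_x$ is over uniform $x\in\mathbb F_2^n$.

### 1.4 Organization

Section 2 defines the model. Section 3 proves the contraction bound, and Section 4 applies it along a stream. Section 5 derives the description of the memory, Section 6 compares the method with earlier ones, and Section 7 gives the applications.

## 2 The setup

The vectors $a_1,\dots,a_T$ are drawn independently from a distribution $\mu$ on $\mathbb F_2^n$, independently of $x$. We need only one property of $\mu$.

**Assumption 1 (Min-entropy).** For every $a$, we have $\mu(a)\le2^{-k}$.

Necessarily $k\le n$, and the uniform distribution has $k=n$.

**Definition 1 (Streaming algorithms).** An *$(S,T)$-algorithm* consists of an initial state $\rho_0$ on $S$ qubits and quantum channels $\Phi_{t,a,b}$ on $S$ qubits, for $t\in[T]$, $a\in\mathbb F_2^n$ and $b\in\mathbb F_2$. On reading the $t$th sample $(a,b)$, it applies $\Phi_{t,a,b}$. Its memory state given $x$ therefore satisfies
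$$\rho_{0,x}=\rho_0,\qquad \rho_{t,x}=\mathbb E_{a\sim\mu}\,\Phi_{t,a,\langle a,x\rangle}(\rho_{t-1,x}).$$
Its output is obtained by measuring the final state.

Channels include intermediate measurements, resets and private randomness. Our bounds on success probability and advantage also hold with free public randomness, by conditioning on it.

**Definition 2 (Tests and values).** A *test* $H$ assigns to each $x$ a Hermitian $2^S\times2^S$ matrix with $0\preceq H(x)\preceq I$. For a flat $C$, set
$$H[C]=\mathbb E_{x\in C}H(x),\qquad \operatorname{val}_H(C)=\lambda_{\max}(H[C])\in[0,1].$$

A test describes a verifier who knows $x$ and accepts a state $\rho$ with probability $\operatorname{tr}(H(x)\rho)$. The value is the best acceptance probability for someone who knows only that $x$ is uniform on $C$.

Let $\widehat H(a)=\mathbb E_x\chi_a(x)H(x)$. These matrices are Hermitian and have norm at most $1$. Orthogonality of the characters gives
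$$H[x_0+V^\perp]=\sum_{a\in V}\chi_a(x_0)\widehat H(a), \tag{1}$$
$$\sum_{a}\widehat H(a)^2=\mathbb E_xH(x)^2\preceq I. \tag{2}$$

## 3 Main result: An iterated information contraction bound

Our main technical result says that, for a fixed test, few systems of $m$ equations are worth noticeably more than all of their subsystems.

**Definition 3 (Essential subspaces).** A subspace $W$ is *$\delta$-essential* for $H$ if there is an $x_0$ such that
$$\operatorname{val}_H(x_0+W^\perp)\ge\operatorname{val}_H(x_0+V^\perp)+\delta\qquad\text{for every subspace }V\subsetneq W. \tag{3}$$

**Theorem 2 (Contraction bound).** *Let $H$ be a test on $S$ qubits, let $m\ge1$, and let $\delta\in(0,1]$. The number of $\delta$-essential subspaces of dimension $m$ is at most*
$$2^S\left(2^{3m+5}\delta^{-4}\right)^m.$$

The bound does not depend on $n$. For comparison, $\mathbb F_2^n$ has at least $2^{m(n-m)}$ subspaces of dimension $m\le n$.

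*Proof.* Let $\mathbf a=(a_1,\dots,a_m)$ be linearly independent, let $\mathbf b\in\mathbb F_2^m$, and let $z\in\mathbb R$. For $0\le j<m$, define
$$F_j=\{x:\langle a_i,x\rangle=b_i\text{ for all }i\le j\},\qquad G_j=g\big(zI-H[F_j]\big),$$
where $g(s)=1/\max(s,\delta)$ is applied to the eigenvalues. The matrix $G_j$ is Hermitian, has norm at most $1/\delta$, and depends on $\mathbf a$ only through $a_1,\dots,a_j$. Define the *path operator*
$$P_z(\mathbf a,\mathbf b)=G_0\widehat H(a_1)\,G_1\widehat H(a_2)\cdots G_{m-1}\widehat H(a_m).$$

We use two lemmas, proved below. The first bounds the total size of the path operators.

**Lemma 1 (Iterated Bessel inequality).** *For every $z$ and $\mathbf b$,*
$$\sum_{\mathbf a}\|P_z(\mathbf a,\mathbf b)\|_F^2\le2^S\delta^{-2m},$$
*where the sum is over linearly independent $m$-tuples.*

The second shows that every essential subspace contributes to this total. Put $\eta=2^{-m^2-1}\delta^{m+1}/m$.

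**Lemma 2 (Path expansion).** *If $W$ is $\delta$-essential and has dimension $m$, then there are an ordered basis $\mathbf a$ of $W$, a vector $\mathbf b$, and a number $\lambda\in[0,1]$ such that*
$$\|P_z(\mathbf a,\mathbf b)\|\ge2^{-m^2-1}\qquad\text{for all }z\in[\lambda,\lambda+\eta].$$

Let $N$ be the number of essential subspaces of dimension $m$. Different subspaces have different bases, and $[\lambda,\lambda+\eta]\subseteq[0,2]$. The two lemmas therefore give
$$N\,\eta\,2^{-2m^2-2}\le\int_0^2\sum_{\mathbf b}\sum_{\mathbf a}\|P_z(\mathbf a,\mathbf b)\|_F^2\,dz\le2^{m+1}\,2^S\delta^{-2m}.$$
Hence $N\le2^S\,m\,2^{3m^2+m+4}\delta^{-3m-1}$. Since $m2^{m+4}\le2^{5m}$ and $3m+1\le4m$, the theorem follows. ∎

*Proof of Lemma 1.* Set $Q_0=I$ and $Q_j=Q_{j-1}G_{j-1}\widehat H(a_j)$, so that $Q_m=P_z(\mathbf a,\mathbf b)$. Fix $a_1,\dots,a_{j-1}$. This fixes $Q_{j-1}$ and $G_{j-1}$. Extending the sum to all $a_j$ and applying (2), we get
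$$\sum_{a_j}\|Q_j\|_F^2\le\operatorname{tr}\Big(Q_{j-1}G_{j-1}\Big(\sum_a\widehat H(a)^2\Big)G_{j-1}Q_{j-1}^\dagger\Big)\le\delta^{-2}\|Q_{j-1}\|_F^2.$$
Sum out $a_m,a_{m-1},\dots,a_1$ in this order, and use $\|Q_0\|_F^2=2^S$. ∎

*Proof of Lemma 2.* Take $x_0$ as in (3), and write $H_V=H[x_0+V^\perp]$ for $V\subseteq W$. Let $\lambda$ be the largest eigenvalue of $H_W$, and let $\psi$ be a corresponding unit eigenvector.

For every proper subspace $V\subsetneq W$, condition (3) gives $\lambda I-H_V\succeq\delta I$. Also, $(\lambda I-H_V)\psi=(H_W-H_V)\psi$. By (1), it follows that
$$\psi=\sum_{a\in W\setminus V}\chi_a(x_0)\,(\lambda I-H_V)^{-1}\widehat H(a)\,\psi. \tag{4}$$

Apply (4) with $V=\{0\}$, and call the summation index $a_1$. In the term indexed by $a_1$, expand the rightmost $\psi$ using (4) with $V=\operatorname{span}(a_1)$, and call the new index $a_2$. Continue in this way, using $V=\operatorname{span}(a_1,\dots,a_j)$ after $j$ steps. This subspace is proper whenever $j<m$.

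After $m$ steps, the indices range over the ordered bases of $W$. For such a basis, put $b_i=\langle a_i,x_0\rangle$. Then $F_j=x_0+\operatorname{span}(a_1,\dots,a_j)^\perp$, and the inverses in the expansion are the matrices $G_j$ at $z=\lambda$. Thus
$$\psi=\sum_{\mathbf a\text{ ordered basis of }W}\pm\,P_\lambda(\mathbf a,\mathbf b)\,\psi .$$
There are at most $2^{m^2}$ terms, so one of them satisfies $\|P_\lambda(\mathbf a,\mathbf b)\|\ge2^{-m^2}$.

Fix that term, and let $z\in[\lambda,\lambda+\eta]$. We still have $zI-H[F_j]\succeq\delta I$ for all $j<m$, so $G_j(z)$ is the inverse of this matrix. Consequently,
$$\|G_j(\lambda)-G_j(z)\|=(z-\lambda)\,\|G_j(\lambda)G_j(z)\|\le\eta\delta^{-2}.$$
Replacing the $m$ inverses one at a time gives
$$\|P_z(\mathbf a,\mathbf b)-P_\lambda(\mathbf a,\mathbf b)\|\le m\eta\delta^{-m-1}=2^{-m^2-1},$$
which proves the lemma. ∎

## 4 A reduction to affine subspaces

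Theorem 2 concerns a single test. We now apply it at every step of a stream, to compare the algorithm with someone who knows fewer than $m$ equations.

**Theorem 3.** *Under Assumption 1, for every $(S,T)$-algorithm, test $H$, integer $m\ge1$ and $\delta\in(0,1]$,*
$$\mathbb E_x\operatorname{tr}\big(H(x)\rho_{T,x}\big)\le\max_{\operatorname{codim}C<m}\operatorname{val}_H(C)+T\delta+T\,2^S\left(2^{5m+4-k}\,T\,\delta^{-4}\right)^m.$$

*Proof.* We first move the test backward in time. Set $H_T=H$ and
$$H_{t-1}(x)=\mathbb E_{a\sim\mu}\,\Phi^\dagger_{t,a,\langle a,x\rangle}\big(H_t(x)\big).$$
The adjoint of a channel is positive and unital, so every $H_t$ is a test. Write $v_t=\operatorname{val}_{H_t}$. Then
$$\mathbb E_x\operatorname{tr}\big(H(x)\rho_{T,x}\big)=\operatorname{tr}\big(H_0[\mathbb F_2^n]\rho_0\big)\le v_0(\mathbb F_2^n). \tag{5}$$

Next we define an auxiliary classical process of flats $C_0,\dots,C_T$, each of codimension less than $m$. Start from $C_0=\mathbb F_2^n$. At step $t$:

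1. Draw $a_t\sim\mu$ independently of the past. Draw a fresh uniform point $y_t\in C_{t-1}$, and set $b_t=\langle a_t,y_t\rangle$.
2. Let $C_t^+=\{x\in C_{t-1}:\langle a_t,x\rangle=b_t\}$.
3. If $\operatorname{codim}C_t^+<m$, set $C_t=C_t^+$. Otherwise $\operatorname{codim}C_t^+=m$, and we let $C_t$ maximize $v_t$ among the flats strictly containing $C_t^+$. Ties are broken by a fixed rule.

The process has no hidden vector of its own, and serves only to bound (5).

Given $C_{t-1}$, $a_t$ and $b_t$, the point $y_t$ is uniform on $C_t^+$. Therefore
$$H_{t-1}[C_{t-1}]=\mathbb E\Big[\Phi^\dagger_{t,a_t,b_t}\big(H_t[C_t^+]\big)\ \Big|\ C_{t-1}\Big].$$
We have $H_t[C_t^+]\preceq v_t(C_t^+)I$, and positive unital maps preserve this inequality. Hence
$$v_{t-1}(C_{t-1})\le\mathbb E\big[v_t(C_t^+)\mid C_{t-1}\big]. \tag{6}$$

Let $\mathcal B_t$ be the set of $m$-dimensional subspaces that are $\delta$-essential for $H_t$. This set is not random. If $C_t^+$ has codimension $m$ and $W(C_t^+)\notin\mathcal B_t$, then some strictly larger flat has value greater than $v_t(C_t^+)-\delta$. Since values lie in $[0,1]$, in all cases
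$$v_t(C_t^+)\le v_t(C_t)+\delta+\mathbf 1\{W(C_t^+)\in\mathcal B_t\}. \tag{7}$$

Combining (6) and (7) over all steps gives
$$v_0(\mathbb F_2^n)\le\mathbb E\,v_T(C_T)+T\delta+\sum_{t=1}^T\Pr\big[W(C_t^+)\in\mathcal B_t\big]. \tag{8}$$
The first term is at most $\max_{\operatorname{codim}C<m}\operatorname{val}_H(C)$. For the last term we use Raz's estimate, whose proof we include below.

**Lemma 3 (cf. [17]).** *For every fixed subspace $B$ of dimension $m$ and every $t\le T$,*
$$\Pr\big[W(C_t^+)=B\big]\le\left(T\,2^{2m-1-k}\right)^m.$$

By Theorem 2 and a union bound, each probability in (8) is at most
$$2^S\left(2^{3m+5}\delta^{-4}\right)^m\left(T2^{2m-1-k}\right)^m=2^S\left(2^{5m+4-k}T\delta^{-4}\right)^m.$$
Together with (5), this proves the theorem. ∎

*Proof of Lemma 3.* Write $W_s=W(C_s)$ and $W_s^+=W(C_s^+)$. Then
$$W_0=\{0\},\qquad W_s\subseteq W_s^+=W_{s-1}+\operatorname{span}(a_s).$$
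Passing from $W_s^+$ to $W_s$ cannot increase the dimension of the intersection with $B$. Passing from $W_{s-1}$ to $W_s^+$ increases it by at most one, and can do so only if $a_s\in W_{s-1}+B$.

The subspace $W_{s-1}+B$ is determined before $a_s$ is drawn and has at most $2^{2m-1}$ elements. Given the past, it therefore contains $a_s$ with probability at most $p=2^{2m-1-k}$.

If $W_t^+=B$, this must have happened at $m$ or more steps. Any fixed set of $m$ steps has this property with probability at most $p^m$, and there are at most $T^m$ such sets. ∎

## 5 Implications of the general bound

We now fix the parameters and state the result in terms of the memory itself. The joint state of the secret and the memory is
$$\rho_{XM}=\mathbb E_x\,|x\rangle\langle x|\otimes\rho_{T,x}.$$
For a flat $C$, let $U_C=\mathbb E_{x\in C}|x\rangle\langle x|$. Let $\mathcal K_d$ be the convex hull of the states $U_C\otimes\sigma$, where $\operatorname{codim}C\le d$ and $\sigma$ is any state on $S$ qubits.

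**Theorem 4.** *Suppose that Assumption 1 holds with $k\ge100$, and that $S\le k^2/100$ and $T\le2^{k/50}$. Put $d=\lceil2S/k\rceil$. For every $(S,T)$-algorithm and every test $H$,*
$$\mathbb E_x\operatorname{tr}\big(H(x)\rho_{T,x}\big)\le\max_{\operatorname{codim}C\le d}\operatorname{val}_H(C)+2\cdot2^{-k/25}. \tag{9}$$
*Consequently, some $\kappa\in\mathcal K_d$ satisfies $d_{\rm tr}(\rho_{XM},\kappa)\le2\cdot2^{-k/25}$.*

*Proof.* Apply Theorem 3 with $m=d+1$ and $\delta=2^{-3k/50}$. We have $m\le k/50+2\le k/25$, so
$$2^{5m+4-k}\,T\,\delta^{-4}\le2^{0.2k+4-k+0.02k+0.24k}\le2^{-k/2}.$$
Since $m\ge2S/k+1$, we get $2^S2^{-km/2}\le2^{-k/2}\le\delta$. The total error is thus at most $2T\delta\le2\cdot2^{-k/25}$, which proves (9).

For the second claim, identify a test with the block-diagonal operator $\sum_x|x\rangle\langle x|\otimes H(x)$. All the states involved are block diagonal, so
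$$d_{\rm tr}(\rho_{XM},\kappa)=\max_H\operatorname{tr}\big(H(\rho_{XM}-\kappa)\big).$$
The set of tests and $\mathcal K_d$ are both compact and convex. By the minimax theorem,
$$\min_{\kappa\in\mathcal K_d}d_{\rm tr}(\rho_{XM},\kappa)=\max_H\Big(\operatorname{tr}(H\rho_{XM})-\max_{\kappa\in\mathcal K_d}\operatorname{tr}(H\kappa)\Big).$$
The inner maximum equals $\max_{\operatorname{codim}C\le d}\operatorname{val}_H(C)$, so (9) applies. ∎

**Remark 1 (The leading constant).** Suppose that $k\to\infty$, $S=o(k^2)$ and $\log T=o(k)$. For fixed $\gamma>0$, take $m=\lceil(1+\gamma)S/k\rceil+1$ and $\delta=1/(kT)$ in Theorem 3. The base of the $m$th power is then $2^{-(1-o(1))k}$. Hence $\rho_{XM}$ is within distance $o(1)$ of $\mathcal K_{\lceil(1+\gamma)S/k\rceil}$.

For uniform $\mu$, the leading constant is optimal. An algorithm can store $j=\lfloor S/(n+1)\rfloor$ samples. Consider the test that accepts if the stored equations are linearly independent and are satisfied by $x$. It accepts this algorithm with probability at least $1-2^{j-n}$, while its value on every flat of codimension less than $j$ is at most $1/2$.

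## 6 Relation to other lower bound methods

### 6.1 Information contraction

For $m=1$, Lemma 1 amounts to $\sum_a\|\widehat H(a)\|_F^2\le2^S$. This is the operator counterpart of the bound in [1] for orthogonal perturbations, where the total alignment is controlled by the size of the message alphabet. On its own, it is useful here only when $S<k$. Iterating it replaces this condition by $S\lesssim km$, and Theorem 3 allows $m$ to be a constant fraction of $k$.

### 6.2 Arguments based on posteriors

The classical proofs [9, 17, 18] condition on a memory state and then decompose or truncate the posterior of $x$. A quantum memory has no distinguished basis to condition on, and measuring it may destroy coherence that the algorithm uses later.

Our process of flats is a dual form of Raz's affine simulation. It never measures the memory, which appears only through the largest eigenvalue of $H_t[C]$. The corresponding eigenvector may be any superposition. Identity (4) removes it from the argument, leaving path operators that can be counted.

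## 7 Applications

### 7.1 Learning, prediction and testing

Call a stream *null* if its labels $b_t$ are uniform bits, independent of each other and of the vectors $a_t$.

**Theorem 5.** *Under the hypotheses of Theorem 4, every $(S,T)$-algorithm satisfies the following.*

1. *It outputs $x$ with probability at most $3\cdot2^{-k/25}$.*
2. *Given a fresh $a\sim\mu$, it predicts $\langle a,x\rangle$ with probability at most $\frac12+\frac52\cdot2^{-k/25}$.*
3. *Its final state, averaged over $x$, is within trace distance $\frac52\cdot2^{-k/50}$ of its final state on a null stream.*

Theorem 1 is the case of uniform $\mu$, with $k=n$.

*Proof.* Recall that $d\le k/25$ and $k\le n$.

*Learning.* Let $H(x)$ be the measurement operator for the output $x$. Since $\sum_xH(x)=I$, every flat of codimension at most $d$ satisfies $H[C]\preceq I/|C|\preceq2^{d-n}I$. Now (9) bounds the success probability by $2^{d-n}+2\cdot2^{-k/25}\le3\cdot2^{-k/25}$.

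*Prediction.* Fix $t\le T$ and put $\widehat\rho_t(a)=\mathbb E_x\chi_a(x)\rho_{t,x}$. The best probability of predicting $\langle a,x\rangle$ from the memory at time $t$ is $\frac12+\frac12\mathbb E_{a\sim\mu}\|\widehat\rho_t(a)\|_1$. Let $O_a=\operatorname{sign}(\widehat\rho_t(a))$, which is Hermitian of norm at most $1$. The test
$$H(x)=\tfrac12\big(I+\mathbb E_{a\sim\mu}\chi_a(x)O_a\big)$$
accepts with exactly this probability. On a flat $C=x_0+W^\perp$ of codimension at most $d$,
$$H[C]=\tfrac12\Big(I+\sum_{a\in W}\mu(a)\chi_a(x_0)O_a\Big)\preceq\tfrac12\big(1+2^{d-k}\big)I.$$
Applying (9) to the first $t$ steps gives
$$\mathbb E_{a\sim\mu}\|\widehat\rho_t(a)\|_1\le2^{d-k}+4\cdot2^{-k/25}\le5\cdot2^{-k/25}. \tag{10}$$
Taking $t=T$ proves the second claim.

*Testing.* We use a hybrid argument. Let $\bar\rho_t=\mathbb E_x\rho_{t,x}$, and let $\mathcal N_t=\mathbb E_{a\sim\mu}\frac12(\Phi_{t,a,0}+\Phi_{t,a,1})$ be the update on a null stream. Then
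$$\bar\rho_t=\mathcal N_t(\bar\rho_{t-1})+\tfrac12\,\mathbb E_{a\sim\mu}\,(\Phi_{t,a,0}-\Phi_{t,a,1})\big(\widehat\rho_{t-1}(a)\big).$$
Channels do not increase the trace norm of a Hermitian matrix. By (10), the second term has trace norm at most $5\cdot2^{-k/25}$. Summing over the steps, the two final states differ by at most $5T\cdot2^{-k/25}\le5\cdot2^{-k/50}$ in trace norm. ∎

**Remark 2.** Theorem 5 also holds when each label is flipped independently with a fixed probability, because the noise can be absorbed into the channels.

### 7.2 Sparse equations

Let $\mu$ be uniform on the vectors of Hamming weight $w\le n/2$. Then $k=\log\binom nw\ge w\log(n/w)$, and Theorem 5 gives the following.

**Corollary 1.** *Suppose that $\binom nw\ge2^{100}$. Learning $x$ with constant probability above $1/4$ from random equations of weight $w$ requires $\Omega(w^2\log^2(n/w))$ qubits or $(n/w)^{\Omega(w)}$ samples.*

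The memory bound is quadratic when $w=\Theta(n)$. For $w=o(n)$, we do not recover the classical memory bound $\Omega(nw)$ of [9].

### 7.3 Encryption against bounded quantum storage

In Raz's encryption scheme [17], the key is a uniform $x\in\mathbb F_2^n$. The $t$th message bit $s_t$ is sent as $(a_t,\langle a_t,x\rangle+s_t)$, with $a_t$ uniform. The honest parties are classical and use $O(n)$ bits of memory.

**Corollary 2.** *Let $n\ge100$, and fix two messages of the same length $T\le2^{n/50}$. A one-pass attacker with at most $n^2/100$ qubits distinguishes their encryptions with advantage at most $5\cdot2^{-n/50}$.*

*Proof.* For a fixed message $s$, apply part 3 of Theorem 5 to the channels $\Phi_{t,a,b+s_t}$. Their final state on a null stream does not depend on $s$. The triangle inequality gives the claim. ∎

Our proof uses both the single pass and the linearity of the labels. It does not address multiple passes or general extractor matrices. The classical bounded-storage literature, beginning with [3], contains other protocols whose security against quantum storage we have not examined.
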